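# Pisot's $d^{\rm th}$ root conjecture in several variables

Claude

*Autonomous unpublished manuscript*

## Abstract

Suppose that all Taylor coefficients of a rational function of $m$ variables are $d^{\rm th}$ powers in a field $k$, finitely generated over $\mathbf Q$. We prove that their $d^{\rm th}$ roots can be chosen in $k$ so as to be the Taylor coefficients of another rational function. For $m=1$ this is Pisot's conjecture, proved by Zannier. For $m>1$ the coefficients need not be given by exponential polynomials, and the main point is that the assumption forces the denominator to be a product of binomials. One may also allow $N^{m-\delta}$ exceptional coefficients in a box of side $N$; the conclusion then holds outside finitely many hyperplanes.

## Introduction

Let $k$ be a field finitely generated over $\mathbf Q$, let $X=(X_1,\dots,X_m)$, and consider a *rational series*
$$R(X)=\frac{P(X)}{Q(X)}=\sum_{n\in\mathbf N^m}b(n)X^n,\tag{1}$$
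where $P,Q\in k[X]$ are coprime and $Q(0)=1$. Fix $d\ge2$ and suppose that each $b(n)$ is a $d^{\rm th}$ power in $k$. Can one choose $d^{\rm th}$ roots $a(n)$ so that $\sum a(n)X^n$ is rational?

For $m=1$ this was Pisot's conjecture, and it is a question about exponential polynomials. In $j$ variables these are the functions
$$E(t)=\sum_iB_i(t)\beta_i^t,\qquad t\in\mathbf N^j,\tag{2}$$
where $B_i\in\bar k[T_1,\dots,T_j]$ and the *bases* $\beta_i\in(\bar k^*)^j$ are distinct. The representation (2) is unique. After Rumely and van der Poorten [RvdP] had reduced the problem to number fields, Zannier [Z1] proved the following.

**(Z)** *Let $K$ be finitely generated over $\mathbf Q$. If an exponential polynomial in one variable, with coefficients and bases in $K$, is a $d^{\rm th}$ power in $K$ at every $t\in\mathbf N$, then it is the $d^{\rm th}$ power of an exponential polynomial over $\bar K$.*

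This was extended to monic equations by Ferretti and Zannier [FZ], and to covers of algebraic groups by Corvaja [C] and Zannier [Z2]. See [GSW] for function fields and [BGM] for a density statement under GRH. For simple recurrences with a dominant root, Corvaja and Zannier [CZ] obtain an identity on a progression from infinitely many $d^{\rm th}$ powers. Vojta's conjecture, of which a proof has recently been announced [O], bears on the removal of the dominant root; we make no use of it.

As regards the series (1), these results concern exponential polynomials, which correspond to denominators $Q_1(X_1)\cdots Q_m(X_m)$. A general rational series is quite different. The coefficients of $1/(1-X_1-X_2)$, for instance, satisfy no recurrence with constant coefficients along the diagonal, and their squares have the irrational generating function $((1-X_1-X_2)^2-4X_1X_2)^{-1/2}$. Moreover, applying (Z) to each row does not show how to fit the rows together.

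The closest results we know for general series are due to Bell, Nguyen and Zannier [BNZ] and to Bell and Smertnig [BS]. They show that a D-finite series is rational, with a product of binomials as denominator, if its coefficients have very small height or lie in a finitely generated group. Here a *binomial* is a polynomial $1-cX^e$, with $c\ne0$ and $e\in\mathbf N^m\setminus\{0\}$.

We answer the question for every $m$. Let $\mathcal E(N)$ be the number of $n\in[0,N]^m$ such that $b(n)$ is not a $d^{\rm th}$ power in $k$.

**Theorem.** *Let $R$ be a rational series as in* (1), *and let $d\ge2$.*

(a) *If every $b(n)$ is a $d^{\rm th}$ power in $k$, there is a rational series $\sum a(n)X^n$ over $k$ such that $a(n)^d=b(n)$ for all $n\in\mathbf N^m$. Moreover, $Q$ is a product of binomials over $\bar k$.*

(b) *In general, either there is a rational series $\sum a(n)X^n$ over $k$ such that $a(n)^d=b(n)$ for all $n$ outside finitely many hyperplanes, or there is $c>0$ such that*
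$$\mathcal E(N)\ge N^{m-c/\log\log N}\qquad\text{for all large }N.$$

The proof uses (Z); what is new is the case $m\ge2$.

*Remark* 1. By (b), if $\mathcal E(N)\le N^{m-\delta}$ for some $\delta>0$ and infinitely many $N$, then all the exceptions lie on finitely many hyperplanes. These cannot be avoided, as one sees when $R$ does not depend on $X_m$. One would like to assume only that $\mathcal E(N)=o(N^m)$. We have not been able to prove this for $m\ge2$. Congruences modulo a fixed prime will not suffice, since almost all binomial coefficients are divisible by that prime.

*Remark* 2. In (a), the $b(n)$ turn out to be given piecewise by exponential polynomials. This structure can fail on a cone of $d^{\rm th}$ powers, even one of positive density. Put $\phi(z)=z+2+z^{-1}$ and
$$R=\prod_{i=1}^4\frac1{1-X_i}\cdot\left(1-X_5\,\phi\Big(\frac{1-X_1}{1-X_2}\Big)\phi\Big(\frac{1-X_3}{1-X_4}\Big)\right)^{-1}.$$
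When $n_1,\dots,n_4\ge n_5$, only the constant term of $\phi^{n_5}$ contributes to $b(n)$, so that $b(n)=\binom{2n_5}{n_5}^2$.

*Proof of theorem.* The plan is as follows. We first show that a rational series over $\mathbf F_p$ whose coefficients miss a residue has a product of binomials as denominator. To do so we walk along the edges of the Newton polytope of the denominator, comparing the Laurent expansions at consecutive vertices. (For these expansions see [GKZ, Ch. 6]; the comparison is in the spirit of wall-crossing formulas such as [BV].) Since $d^{\rm th}$ powers miss residues when $p\equiv1\pmod d$, it follows that $b$ is piecewise an exponential polynomial, and we apply (Z) one variable at a time. For (b) we apply the result over $\mathbf F_p$ to the series $\sum_nb(w+p^sn)X^n$, after showing that a nonbinomial pole survives in many of them.

Call a subset of $\mathbf Z^m$ *semilinear* if it is a finite Boolean combination of residue classes and half-spaces defined over $\mathbf Z$. Examples are the *simple sets*
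$$\{n_0+t_1v_1+\cdots+t_jv_j:\ t\in\mathbf N^j\},\qquad 0\le j\le m,$$
where $n_0,v_i\in\mathbf N^m$ and the $v_i$ are linearly independent. Every semilinear subset of $\mathbf N^m$ is a finite disjoint union of simple sets ([GS], [ES]).

A function $\mathbf Z^m\to\mathbf F_p$ will be called *tame* if its level sets are semilinear. Tameness is preserved by sums and by $GL_m(\mathbf Z)$. We identify a formal Laurent series with its coefficient function.

Let $F=U/V$ be a quotient of Laurent polynomials over $\mathbf F_p$, and let $v$ be a vertex of the Newton polytope of $V$. Write $V=\alpha X^v(1-W)$, where $W$ has no constant term. Some linear form is positive on all exponents of $W$, so we may define the *expansion at $v$* by
$$F^v=\alpha^{-1}X^{-v}U\sum_{i\ge0}W^i.$$

**Lemma 1.** *Let $c$ be tame. If $F^v+c:\mathbf Z^m\to\mathbf F_p$ is not surjective, then $F^v$ is tame.*

*Proof.* We use induction on $m$, the case $m=0$ being trivial. The main step is to prove that $J:=F^v-F^{v'}$ is tame when $v'$ is joined to $v$ by an edge.

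After a monomial change of variables, and after multiplying $U,V$ by a monomial, we have $v=0$ and $v'=(h,0,\dots,0)$ with $h>0$. Write $X=(x,y)$ and $n=(t,\mu)$, with $\mu\in\mathbf Z^{m-1}$. Since the edge is a face, there is a real linear form $\lambda$ such that
$$V=V_0(x)+\sum_{\lambda(\nu)>0}V_\nu(x)y^\nu,$$
where $V_0$ is a polynomial of degree $h$ and $V_0(0)\neq0$. Perturbing $\lambda$, we may assume it injective on $\mathbf Z^{m-1}$.

For a ring $B$, let $B\{y\}$ be the ring of series $\sum f_\mu y^\mu$, $f_\mu\in B$, with only finitely many nonzero terms in each half-space $\lambda(\mu)\le C$. The polynomial $V$ is invertible in $\mathbf F_p(x)\{y\}$. There we have $F=\sum f_\mu(x)y^\mu$, with
$$V_0f_\mu=U_\mu-\sum_{\lambda(\nu)>0}V_\nu f_{\mu-\nu}.\tag{3}$$
The series $F^v$ and $F^{v'}$ lie in $\mathbf F_p((x))\{y\}$ and $\mathbf F_p((1/x))\{y\}$ respectively, and each gives $U$ when multiplied by $V$. So they are obtained by expanding every $f_\mu$ at $x=0$ and at $x=\infty$ respectively.

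Choose $M\ge1$ such that $V_0$ divides $1-x^M$ and all moduli used in describing the level sets of $c$ divide $M$. For fixed $\mu$, each inequality in that description has a constant truth value for large $t$. Hence $c(i+aM,\mu)$ has a constant value $c_i(\mu)$ for large $a$. Only the inequalities not involving $t$ survive in this limit, so $c_i$ is tame on $\mathbf Z^{m-1}$.

We claim that every $(1-x^M)f_\mu$ is a Laurent polynomial. If not, take a counterexample with $\lambda(\mu)$ minimal. By (3), $(1-x^M)^2f_\mu$ is a Laurent polynomial. Thus
$$\Delta(t):=F^v(t+M,\mu)-F^v(t,\mu)$$
has period $M$ for large $t$, and is nonzero for arbitrarily large $t$. For such a $t$ and all $a\ge0$,
$$(F^v+c)(t+aM,\mu)=(F^v+c)(t,\mu)+a\Delta(t).$$
The right side takes every value in $\mathbf F_p$, a contradiction.

We may therefore write
$$(1-x^M)F=\sum_{i=0}^{M-1}x^iG_i(x^M,y),\qquad G_i\in\mathbf F_p[z^{\pm1}]\{y\}.$$
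The two expansions of $1/(1-x^M)$ differ by $\sum_{a\in\mathbf Z}x^{aM}$. So $J$ has period $M$ in $t$, and $\sum_\mu J(i,\mu)y^\mu=G_i(1,y)$.

This last series is rational. Indeed, $\mathbf F_p[x^{\pm1},y^{\pm1}]$ is integral over $\mathbf F_p[x^{\pm M},y^{\pm1}]$, so $V$ divides a nonzero Laurent polynomial $\tilde V(x^M,y)$. Then $\tilde V(z,y)G_i(z,y)$ is a Laurent polynomial $\tilde U_i(z,y)$. If $z-1$ divides $\tilde V$, it divides $\tilde U_i$, and we cancel it. Thus we may assume $\tilde V(1,y)\ne0$. Now $G_i(1,y)$ is the expansion of $\tilde U_i(1,y)/\tilde V(1,y)$ at the vertex which minimizes $\lambda$.

For fixed $\mu$ and large $t$ we have $F^{v'}(t,\mu)=0$. Hence every value $J(i,\mu)+c_i(\mu)$ is a value of $F^v+c$. By induction each $J(i,\cdot)$ is tame, and so is $J$.

Now $F^v+c=F^{v'}+(J+c)$, so the assumption of the lemma holds at $v'$ as well. The edge graph of a polytope is connected, so any two vertex expansions differ by a tame function. Take an integral linear form $\ell$ injective on the exponents of $V$, and let $v_0,v_1$ be the vertices where it is least and greatest. For large $C$, the function $F^{v_1}$ vanishes on $\{\ell>C\}$, so $F^{v_0}$ agrees there with the tame function $F^{v_0}-F^{v_1}$. On $\{\ell\le C\}$ it has finite support. Hence $F^{v_0}$ is tame, and so is $F^v$. $\square$

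**Lemma 2.** *Suppose that a rational series $F\in\mathbf F_p[[X]]$ has a pole along an absolutely irreducible polynomial with at least three terms. Then every nonzero element of $\mathbf F_p$ is a coefficient of $F$.*

*Proof.* The Taylor series is the expansion at the vertex $0$. If it misses a nonzero value, it is tame by Lemma 1. Splitting its level sets into simple sets, we write $F$ as a linear combination of fractions $X^{n_0}/\prod(1-X^{v_i})$. But all irreducible factors of $1-X^{v}$ over $\bar{\mathbf F}_p$ are binomials. $\square$

We return to characteristic zero and embed $\bar k$ in $\mathbf C$. A *reduction* of a finitely generated ring $A\subset\mathbf C$ is a homomorphism $A\to\mathbf F_p$, denoted by a bar. The algebra $A\otimes\mathbf Q$ maps onto a number field, and $A$ has a reduction for each large prime which splits completely in that field. In particular, for all large $x$ it has one with $x\le p\le 2x$.

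We say that a property holds for *almost all reductions* if it holds for all reductions of some such $A$. By enlarging $A$ we can impose finitely many such properties at once. For almost all reductions, $p$ exceeds a given bound, given nonzero numbers remain nonzero, and a given irreducible polynomial over $\mathbf C$ remains absolutely irreducible (the Bertini–Noether theorem, [FJ, §9.4]). The following also holds for almost all reductions:

$(*)$ *Not every element of $\mathbf F_p$ is a $d^{\rm th}$ power, but $\overline{b(n)}$ is one whenever $b(n)$ is a $d^{\rm th}$ power in $k$.*

To see this, let $A$ contain generators of $k$, the coefficients of $P$ and $Q$, a primitive $d^{\rm th}$ root of unity and $1/d$. Replace $A$ by its integral closure, which is again finitely generated. Then $d\mid p-1$, and $A$ contains each $b(n)$ together with its $d^{\rm th}$ roots in $k$.

Assume now the hypothesis of (a), and suppose that $Q$ has an irreducible factor $q$ over $\bar k$ with at least three terms. For almost all reductions, $\bar q$ is absolutely irreducible and has at least three terms. Also $\bar q\nmid\bar P$, as we see by reducing a point where $q=0$ and $P\ne0$. Lemma 2 then contradicts $(*)$. Since $Q(0)=1$, we conclude that *$Q$ is a product of binomials*.

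The shape of the coefficients in this situation is known (compare [BS]). We include the proof, which uses the partial fractions of Leinartas [L].

**Lemma 3.** *If the denominator of a rational series over $\bar k$ is a product of binomials, then $\mathbf N^m$ is a finite disjoint union of simple sets, on each of which the coefficient is an exponential polynomial in the parameters $t$.*

*Proof.* Let the denominator be $U_1\cdots U_j$, with $U_i=(1-c_iX^{e_i})^{h_i}$. If the $e_i$ are linearly dependent, there is a nontrivial polynomial relation $\sum\kappa_\nu U^\nu=0$. Choose $\alpha$ of least total degree with $\kappa_\alpha\ne0$, and multiply the series by
$$1=-\sum_{\nu\ne\alpha}(\kappa_\nu/\kappa_\alpha)U^{\nu-\alpha}.$$
In each term some $\nu_i$ exceeds $\alpha_i$, so one binomial disappears from the denominator.

By iteration, the series is a linear combination of fractions $X^{n_0}/\prod(1-c_iX^{e_i})^{h_i}$ with independent $e_i$. Such a fraction is supported on a simple set, where its coefficient is $\prod\binom{t_i+h_i-1}{h_i-1}c_i^{t_i}$. It remains to split into simple sets the atoms of the Boolean algebra generated by these supports. On each resulting piece the old parameters are integral affine functions of the new ones. $\square$

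Observe that an exponential polynomial is periodic modulo any maximal ideal of a finitely generated ring containing its coefficients and the coordinates of the $\beta_i^{\pm1}$. In particular, if it is nonzero at one point, it is nonzero on a whole residue class.

The next lemma is the form of (Z) that we need. For the passage to several variables one could also appeal to [C].

**Lemma 4.** *Let $E$ be as in* (2), *and let $\mathcal G$ be the set of $t\in\mathbf N^j$ for which $E(t)$ is a $d^{\rm th}$ power in $k$. Suppose that $\mathcal G$ meets every residue class, to every modulus. Then there is $M\ge1$ such that, for each $\sigma\in\mathbf N^j$, the function $E(\sigma+Mt)$ is the $d^{\rm th}$ power of an exponential polynomial with values in $k$.*

*Proof.* Let $K/k$ be a finite Galois extension containing the $d^{\rm th}$ roots of unity and the data of $E$. Let $\Gamma\subset K^*$ be generated by the coordinates of the bases and their conjugates, and let $e$ be the order of its torsion subgroup. Then $\Gamma^e$ is free and Galois stable; let $\gamma=(\gamma_1,\dots,\gamma_r)$ be a basis.

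Take $M=de$ and replace $E(t)$ by $E(\sigma+Mt)$, which satisfies the same assumption. Then
$$E(t)=f(t,\gamma^{t_1},\dots,\gamma^{t_j}),\qquad f\in K[T,Z_1^{\pm1},\dots,Z_j^{\pm1}],\tag{4}$$
where each $Z_i$ is an $r$-tuple of variables, and all their exponents in $f$ are divisible by $d$.

First, $E(t)$ is a $d^{\rm th}$ power in $K$ for every $t$. Let $A$ be an integrally closed, finitely generated ring with fraction field $K$, containing the coefficients of $f$ and the $\gamma_i^{\pm1}$. By periodicity, $E(t)$ is a $d^{\rm th}$ power modulo each maximal ideal of $A$. So, if $E(t)\neq0$, the Galois extension $K(E(t)^{1/d})/K$ has trivial Frobenius at every maximal ideal not containing $dE(t)$. By Chebotarev's theorem for finitely generated rings [Se], every element of the Galois group is such a Frobenius. The extension is therefore trivial.

*Claim. Let $K$ be any field finitely generated over $\mathbf Q$, and let $\gamma_1,\dots,\gamma_r\in K^*$ be multiplicatively independent. If $f$ is as in* (4) *and all values $E(t)$ are $d^{\rm th}$ powers in $K$, then $f$ is a $d^{\rm th}$ power in $K[T,Z^{\pm1}]$.*

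The cases $j=0$ and $f=0$ are trivial. For $j=1$, (Z) gives $E(t)=a(t)^d$, and we continue with a computation from [Z1]. Let $\Omega$ be generated by the $\gamma_i$ and the bases of $a$, and let $L$ be the order of its torsion subgroup. The exponential polynomials with bases in the free group $\Omega^L$ form a domain, the group algebra $\bar K[T][\Omega^L]$, which contains $a(Lt)$.

A character of $\Omega^L$ trivial on the $\gamma_i^L$ acts on this algebra and fixes $a(Lt)^d$. It therefore multiplies $a(Lt)$ by a constant. Hence the bases of $a(Lt)$ lie in one coset of $\langle\gamma_1^L,\dots,\gamma_r^L\rangle$. This means that $f=cZ^\nu g^d$, where $g\in\bar K[T,Z^{\pm1}]$ has lexicographic leading coefficient $1$.

Comparing leading terms gives $c\in K$ and $d\mid\nu$, so we may take $\nu=0$. Then $g$ is the only $d^{\rm th}$ root of $f/c$ with leading coefficient $1$, so it is defined over $K$. Evaluating at a point where $E(t)\ne0$ shows that $c$ is a $d^{\rm th}$ power in $K$.

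For $j>1$, fix $t_1,\dots,t_{j-1}$ and leave $T_j,Z_j$ as variables. By the case just treated, the resulting specialization of $f$ is a $d^{\rm th}$ power in the finitely generated field $K(T_j,Z_j)$. By induction over that field, $f$ is a $d^{\rm th}$ power in $K(T,Z)$, hence in the integrally closed ring $K[T,Z^{\pm1}]$. The Claim follows.

Thus $E=H^d$, where $H$ belongs to the domain $\mathcal D$ of exponential polynomials over $K$ with bases in $(\Gamma^e)^j$. For each $d^{\rm th}$ root of unity $\zeta$, choose a $k$-linear map $\pi_\zeta:K\to K$ with kernel $\zeta k$. It is a $K$-linear combination of automorphisms of $K/k$, so $\pi_\zeta(H(t))$ belongs to $\mathcal D$. The product of these functions vanishes on $\mathcal G$, hence identically. So one factor vanishes identically, and the corresponding $\zeta^{-1}H$ has values in $k$. $\square$

We can now finish (a). By Lemmas 3 and 4, $\mathbf N^m$ is a finite disjoint union of simple sets, on each of which $b$ is the $d^{\rm th}$ power of an exponential polynomial with values in $k$. Let $a(n)$ denote these values. Each series $\sum_{t\ge0}t^i\beta^tX^{tv}$ is rational, so $\sum a(n)X^n$ is rational over $\bar k$. Multiplying numerator and denominator by the conjugates of the denominator shows that it is rational over $k$.

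We turn to (b). Put $\theta_i=X_i\,\partial/\partial X_i$ and $\theta=(\theta_1,\dots,\theta_m)$. We need a property of the logarithmic Gauss map; the argument is the classical one for developable hypersurfaces.

**Lemma 5.** *Let $q\in\mathbf C[X_1,\dots,X_l]$ be irreducible, with Newton polytope of dimension $l\ge1$. Then $q$ does not divide $\Phi(\theta_1q,\dots,\theta_lq)$ for any nonzero form $\Phi$. For almost all reductions, the same holds for $\bar q$ and all nonzero forms over $\mathbf F_p$.*

*Proof.* The first assertion is clear for $l=1$. Let $l\ge2$, and let $Y\subset(\mathbf C^*)^l$ be the zero set of $q$. In the coordinates $z_i=\log X_i$, an open part of $Y$ is a graph $z_l=\varphi(z_1,\dots,z_{l-1})$, with $\partial_i\varphi=-\theta_iq/\theta_lq$.

If the assertion fails, then $\Psi(\nabla\varphi)=0$ for a nonzero polynomial $\Psi$, which we take of least degree. The vector field $\mathbf v=(\nabla\Psi)(\nabla\varphi)$ is then not identically zero. Differentiating the relation gives ${\rm Hess}(\varphi)\mathbf v=0$. So $\nabla\varphi$, and with it $\mathbf v$, is constant along the integral curves of $\mathbf v$. These curves are therefore straight, and $\varphi$ is affine on them.

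Thus through each point of a nonempty open subset of $Y$ there passes a translate of a nontrivial one-parameter subgroup, contained in $Y$. Its Zariski closure is a translate of a subtorus of positive dimension. There are countably many subtori $S$, and each set $\{x:xS\subset Y\}$ is Zariski closed. Hence $YS=Y$ for some $S$ of positive dimension. All monomials of $q$ then induce the same character of $S$, contrary to the assumption on the Newton polytope.

We have shown that $(x,\rho)\mapsto\rho\cdot\theta q(x)$ is a dominant map $Y\times\mathbf A^1\to\mathbf A^l$. Consider it over a finitely generated ring $A$ containing the coefficients of $q$. By Chevalley's theorem its image contains an open set $\{D\ne0\}$, with $0\ne D\in A[T_1,\dots,T_l]$. So the map remains dominant under each reduction with $\bar D\ne0$. $\square$

For $s\ge1$, each $F\in\mathbf F_p(X)$ is uniquely a sum of *components modulo $p^s$*,
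$$F=\sum_{w\in[0,p^s)^m}F_w,\qquad F_w\in X^w\,\mathbf F_p(X^{p^s}).$$
If $F=U/V$, they are found by writing $F=UV^{p^s-1}/V^{p^s}$ and sorting the monomials of the numerator. In the same way we may take components with respect to some of the variables only.

Call $\Pi\in\mathbf Z[T_1,\dots,T_m]$ *split* if it is a product, possibly empty, of polynomials of degree $1$ over $\mathbf Z$. The operators $\Pi(\theta)$ commute and create no new poles, and $\Pi(\theta)X^n=\Pi(n)X^n$.

**Lemma 6.** *Let $F\in\mathbf C(X_1,\dots,X_m)$, $m\ge0$.*

(i) *Let $q$ be an irreducible Laurent polynomial such that $\Pi(\theta)F$ has a pole along $q$ for every split $\Pi$. Then, for almost all reductions and all $s\ge1$, at least $(p/2m)^{ms}$ components of $\bar F$ modulo $p^s$ have a pole along $\bar q$.*

(ii) *Suppose that $\Pi(\theta)F\ne0$ for every split $\Pi$. Then, for almost all reductions and all $s\ge1$, at least $(p/2m)^{ms}$ components of $\bar F$ modulo $p^s$ are nonzero. (For $m=0$ this number is read as $1$.)*

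*Proof.* We use induction on $m$, the case $m=0$ being trivial. For $m\ge1$, (i) implies (ii). Indeed, if each pole of $F$ could be removed by a split operator, the product of these operators would turn $F$ into a Laurent polynomial, and further factors $\theta_1-i$ would annihilate it.

To prove (i), make a monomial change of variables and multiply $q$ by a monomial, so that $X=(x,u)$, $x=(x_1,\dots,x_l)$, and $q=q(x)$ is as in Lemma 5. Such a change preserves split operators and permutes the components.

Write $F=U/(q^hg)$, with Laurent polynomials $U,g$ and $q\nmid g$. Let $k_0$ be the field generated by the coefficients of $U,q,g$, and let $\xi\in(\mathbf C^*)^l$ be a zero of $q$ which is generic over $k_0$. Thus a Laurent polynomial $W(x,u)$ over $k_0$ satisfies $W(\xi,u)=0$ only if $q\mid W$. In particular $g(\xi,u)\ne0$ and $(\partial q/\partial x_1)(\xi)\ne0$. Expand
$$F(\xi_1+\varepsilon,\xi_2,\dots,\xi_l,u)=\sum_{i\ge-h}f_i(u)\varepsilon^i.\tag{5}$$

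Suppose that each $f_i$ with $i<0$ were annihilated by a split operator in $u$. Applying the product of these operators to $F$ would remove the negative powers in (5). By the choice of $\xi$, it would then remove the pole along $q$, which is excluded. So (ii) applies by induction to some $f_i$ with $i<0$.

Consider a reduction for which (ii) holds for $f_i$, the conclusion of Lemma 5 holds, $\bar q$ is irreducible and $p\ge2h$. We also require that the $\xi_j$, $g(\xi,u)$ and $(\partial q/\partial x_1)(\xi)$ remain nonzero, so that (5) may be reduced. These conditions hold for almost all reductions.

Let $G$ be a component of $\bar F$ modulo $p^s$ with respect to $u$. It can be written with denominator $\bar q^h\bar g^{p^s}$, and the coefficient of $\varepsilon^i$ in its expansion is the corresponding component of $\bar f_i$. Hence at least $(p/2m)^{(m-l)s}$ of these $G$ have a pole along $\bar q$, of order at most $h$. It now suffices to prove the following.

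*Claim. If $G\in\mathbf F_p(x,u)$ has a pole along $\bar q$ of order $h_0$, $1\le h_0\le h$, then at least $(p/2l)^{ls}$ of its components modulo $p^s$ with respect to $x$ have a pole along $\bar q$.*

First let $s=1$. Take a nonzero $\Phi\in\mathbf F_p[T_1,\dots,T_l]$ of degree $e\le p-h$, with leading form $\Phi_e$. Up to terms with a pole of order less than $h_0+e$, the function $\Phi(\theta_1,\dots,\theta_l)G$ equals
$$(-1)^eh_0(h_0+1)\cdots(h_0+e-1)\,\Phi_e(\theta_1\bar q,\dots,\theta_l\bar q)\,\frac{G}{\b\bar q^{\,e}}.$$
Since $h_0+e-1<p$, Lemma 5 shows that it has a pole along $\bar q$.

On the other hand, this function equals $\sum_w\Phi(w)G_w$. So no nonzero polynomial of degree at most $p-h$ vanishes at all those $w\in\mathbf F_p^l$ for which $G_w$ has a pole along $\bar q$. The number of these $w$ is therefore at least
$$\binom{p-h+l}{l}\ge\Big(\frac p{2l}\Big)^l.$$

Each such $G_w$ has a pole of order at most $ph$. Write $G_w=x^wG'(x^p,u)$. Since $W(x^p)=W(x)^p$ for every $W\in\mathbf F_p[x]$, the function $G'$ has a pole along $\bar q$ of order between $1$ and $h$. The Claim follows by induction on $s$, and with it the lemma. $\square$

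We complete the proof of (b) by distinguishing two cases.

*Suppose first that Lemma* 6(i) *applies to $R$ and to some irreducible factor $q$ of $Q$ with at least three terms.* Consider reductions for which its conclusion and $(*)$ hold, and for which $\bar q$ is absolutely irreducible with at least three terms. For $s\ge0$ and $w\in[0,p^s)^m$ put
$$R_{s,w}=\sum_{n\in\mathbf N^m}\overline{b(w+p^sn)}\,X^n.$$
The component $\bar R_w$ equals $X^wR_{s,w}^{p^s}$. By Lemmas 6 and 2, for at least $(p/2m)^{ms}$ values of $w$ the series $R_{s,w}$ has a coefficient which is not a $d^{\rm th}$ power.

To locate such a coefficient we use the automaton familiar from Christol's theorem [Ch]. The formula for the components shows that $\bar QR_{s,w}$ is a polynomial of degree at most $\max(\deg P,\deg Q)$. So there are at most $p^\kappa$ distinct series $R_{s,w}$, with $\kappa\ge1$ independent of $p$.

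Draw an arrow from each such series $F$ to each of its sections $F_{1,w}$, defined as for $R$. The coefficient of $X^n$ in $F$ is the constant term of the series reached by following the base $p$ digits of $n$. By taking a shortest path, we see that a coefficient which is not a $d^{\rm th}$ power, if there is one, occurs for some $n\in[0,C)^m$, where $C=p^{p^\kappa}$. By $(*)$ we obtain
$$\mathcal E(Cp^s)\ge(p/2m)^{ms}\qquad(s\ge1).$$

For large $N$, choose $p$ between $(\log N)^{1/(2\kappa)}$ and twice that number, and then $s$ with $Cp^s\le N<Cp^{s+1}$. We find
$$\log\mathcal E(N)\ge m\log N-m\log(pC)-m\log(2m)\frac{\log N}{\log p}
=m\log N-O\Big(\frac{\log N}{\log\log N}\Big),$$
which is the second alternative in (b).

*Otherwise, there is a split $\Pi$ such that the denominator of $\Pi(\theta)R=\sum\Pi(n)b(n)X^n$ is a product of binomials.* Apply Lemma 3 to this series. The simple sets with fewer than $m$ parameters lie in hyperplanes, and on them we put $a(n)=0$. On any other piece, parametrized by $n(t)$ with $t\in\mathbf N^m$, we have
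$$\Pi_1(t)\,b(n(t))=E(t)=\sum_iB_i(t)\beta_i^t,\tag{6}$$
where $\Pi_1(t)=\Pi(n(t))$ is split.

Each linear factor $L$ of $\Pi_1$ divides all the $B_i$. To see this, take $\tau\in\mathbf Q^m$ with $L(\tau)=0$ and $\sigma\in\mathbf N^m$, and suppose that $\eta=\sum B_i(\tau)\beta_i^\sigma\ne0$. Take a reduction of a ring containing $1/\eta$, the coordinates of $\tau$ and of the $\beta_i^{\pm1}$, and the coefficients of $P$, $Q$ and the $B_i$. Choose $t\in\mathbf N^m$ with
$$\Pi_1(t)\ne0,\qquad t\equiv\tau\pmod p,\qquad t\equiv\sigma\pmod{p-1}.$$
Then (6) gives $\bar\eta=0$, which is impossible. So $\eta=0$ for all $\sigma$, whence $B_i(\tau)=0$. As $\tau$ is any rational zero of $L$, it follows that $L\mid B_i$.

This argument uses (6) only where $\Pi_1(t)\ne0$, so it may be repeated after cancelling $L$. In the end we get an exponential polynomial $E_1$ with $b(n(t))=E_1(t)$ whenever $\Pi_1(t)\ne0$.

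If, for some piece, there is a residue class on which $E_1(t)$ is never a $d^{\rm th}$ power in $k$, then $\mathcal E(N)\gg N^m$ and the second alternative holds again. If not, Lemma 4 applies to each piece. As in (a), the resulting roots are the coefficients of a rational series over $k$, and $a(n)^d=b(n)$ outside finitely many hyperplanes. $\square$
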